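\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A blowup dichotomy below the energy space]
{A dichotomy for blowup of the mass-critical focusing NLS below the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite time blowup for the focusing mass-critical nonlinear Schr\"odinger equation with mass slightly above that of the ground state, in every dimension in which the spectral property of Merle and Rapha\"el holds. For arbitrary data in $H^s(\R^d)$, $s>0$, we prove that either the solution obeys the exact log-log law, or its Strichartz norm diverges at least like a power of the time to blowup. Such a dichotomy was previously known only in the energy space. The result extends to data with logarithmic regularity, and we show that log-log blowup is stable in that class.
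\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{nls}
iu_t+\Delta u+|u|^{\frac4d}u=0,\qquad u(0)=u_0\in L^2(\R^d),\qquad d\ge1.
\end{equation}
Put $q:=2+\frac4d$. By \cite{CW}, there is a unique solution on a maximal forward interval $[0,T)$, and if $T<\infty$ then the \emph{Strichartz size}
$$
S(t_1,t_2):=\int_{t_1}^{t_2}\int_{\R^d}|u(t,x)|^q\,dx\,dt
$$
satisfies $S(0,T)=\infty$. The mass $M(u):=\|u\|_2^2$ is conserved, and it is invariant under the symmetry $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$. For data in $H^1$, the energy and momentum
$$
E(u):=\tfrac12\|\nabla u\|_2^2-\tfrac1q\|u\|_q^q,\qquad P(u):=\operatorname{Im}\int\bar u\,\nabla u\,dx
$$
are conserved as well.

Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $\Delta Q-Q+Q^{1+4/d}=0$. Solutions with $M(u)<M(Q)$ are global; see \cite{W} for $H^1$ data and \cite{D} for $L^2$ data. Just above this threshold, blowup in $H^1$ was described by Merle and Rapha\"el, \cite{MRann,MRgafa,MRinv,MRcmp,MRjams,R}. They showed that if $T<\infty$, then as $t\to T$
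\begin{equation}\label{H1dich}
\text{either}\quad\|\nabla u(t)\|_2\sim\sqrt{\frac{\log|\log(T-t)|}{T-t}}\quad\text{or}\quad\|\nabla u(t)\|_2\gtrsim\frac1{T-t},
\end{equation}
and that the first behavior is stable. Both cases occur; see also \cite{Pe,BW}. This theory rests on a \emph{spectral property}, recalled in Section~\ref{sec:H1}. It was proved for $d=1$ in \cite{MRann} and verified with numerical assistance for $2\le d\le10$ in \cite{FMR,YRZ}.

Conservation of energy is used throughout these works, and much less is known without it. For $s$ sufficiently close to $1$, blowup solutions in $H^s$ concentrate the mass of $Q$ along a sequence of times, \cite{CRSW,HK,Tz,VZ}. For general $L^2$ data, Kwak and Kwon, \cite{KK}, recently excluded the self-similar rate, and in the radial case they proved a time-averaged log-log bound. These results do not identify the rate of any given solution. Precise asymptotics are available for small rough perturbations of $H^1$ log-log solutions. Stability in $H^s$ for all $s>0$ was proved by Colliander and Rapha\"el, \cite{CR}, for $d=2$. For $d\ge3$ it was proved by Sun and Zheng, \cite{SZ}, when $s>1/(1+\min\{1,\frac4d\})$, and by Ma, Miao, Song, and Zheng, \cite{MMSZ}, for all $s>0$. Certain random $L^2$ perturbations are treated in \cite{FM}. All these arguments start from data that are already in the log-log regime. To our knowledge, no analogue of \eqref{H1dich} was known for any $s<1$.

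The purpose of this paper is to prove one, for all $s>0$ and somewhat beyond. We measure the speed of blowup by the Strichartz size, which makes sense for every solution (compare \cite{CRo}). We measure regularity by the norms
$$
[f]_N:=\Bigl(\int\frac{|\xi|^2}{N^2+|\xi|^2}|\hat f(\xi)|^2\,d\xi\Bigr)^{\frac12},\qquad N>0.
$$
Fix the constants
$$
\mu:=\min\{1,\tfrac4d\},\qquad\kappa:=\mu/8000,\qquad\beta:=2/\kappa.
$$

\begin{definition}
A \emph{modulus} is a positive function $\omega$ on $(0,\infty)$ such that $\omega(N)$ is nonincreasing, $N\omega(N)$ is nondecreasing, and $\omega(N)=O((\log N)^{-\beta})$ as $N\to\infty$. We write $X(\omega)$ for the set of $f\in L^2$ with $[f]_N\le\omega(N)$ for all $N>0$.
\end{definition}

A bounded subset of $H^s$, $0<s<1$, lies in $X(\omega)$ with $\omega(N)=CN^{-s}$. A bounded subset of the larger space
$$
Y:=\{f:\ \log^\beta(2+|\xi|)\,\hat f\in L^2\}
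$$
lies in $X(\omega)$ with $\omega(N)=C\log^{-\beta}(e^\beta+N)$.

\begin{definition}\label{def:ll}
A solution \emph{blows up in the log-log regime} if $T<\infty$ and there exist $u^*\in L^2$ and parameters $\lambda(t),x(t),\gamma(t)$ such that, as $t\to T$, $x(t)$ converges and
\begin{gather}
u(t)-\frac{e^{i\gamma(t)}}{\lambda(t)^{d/2}}\,Q\Bigl(\frac{\cdot-x(t)}{\lambda(t)}\Bigr)\to u^*\quad\text{in }L^2,\label{profile}\\
\lambda(t)^2\,\frac{\log|\log(T-t)|}{T-t}\to2\pi,\label{law}\\
S(0,t)\sim|\log(T-t)|\,\log|\log(T-t)|.\label{size}
\end{gather}
\end{definition}

In the three theorems below, $d\ge1$ is any dimension in which the spectral property holds, and $\alpha,c>0$ depend only on $d$.

\begin{theorem}\label{thm:main}
Let $\omega$ be a modulus and let $u_0\in X(\omega)$ with $M(u_0)<M(Q)+\alpha$. If $T<\infty$, then exactly one of the following holds:
\begin{itemize}
\item[(i)] $u$ blows up in the log-log regime;
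\item[(ii)] $S(0,t)\ge\omega\bigl(c(T-t)^{-1/2}\bigr)^{-\kappa}$ for all $t$ close to $T$.
\end{itemize}
\end{theorem}

For Sobolev data this yields a gap in the possible blowup rates.

\begin{theorem}\label{thm:Hs}
Let $0<s<1$ and let $u_0\in H^s$ with $M(u_0)<M(Q)+\alpha$ and $T<\infty$. Then either $u$ blows up in the log-log regime and
$$
\|u(t)\|_{H^s}\sim\Bigl(\frac{\log|\log(T-t)|}{T-t}\Bigr)^{\frac s2},
$$
or $S(0,t)\gtrsim(T-t)^{-\kappa s/2}$ for all $t$ close to $T$ and
$$
\limsup_{t\to T}\,(T-t)^{\frac s2+\theta}\|u(t)\|_{H^s}=\infty\qquad\text{for every }0<\theta<\kappa s^2/4.
$$
\end{theorem}

The same proof shows that the first alternative is stable.

\begin{theorem}\label{thm:stab}
Let $\omega$ be a modulus. In $\{u_0\in X(\omega):M(u_0)<M(Q)+\alpha\}$, equipped with the $L^2$ topology, the data that blow up in the log-log regime form an open set, on which $T$ is continuous. In particular, the log-log data of mass less than $M(Q)+\alpha$ form an open subset of $Y$, and of $H^s$ for each $0<s<1$.
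\end{theorem}

By Theorem~\ref{thm:Hs}, an $H^1$ solution with the first rate in \eqref{H1dich} and mass less than $M(Q)+\alpha$ satisfies Definition~\ref{def:ll}. Thus Theorem~\ref{thm:stab} extends the stability results of \cite{CR,SZ,MMSZ} to perturbations that lie in no $H^s$ with $s>0$. The pseudoconformal blowup solution has $S(0,t)\sim(T-t)^{-1}$, so (ii) occurs. Our description of (ii) is weaker than the one known in $H^1$: the exponent $\kappa$ is far from optimal, and the lower bound that we prove at all times concerns the Strichartz size and not a Sobolev norm.

The proof shows that a rough solution is shadowed by a chain of $H^1$ solutions with \emph{zero} energy and momentum. We use the $I$-method of \cite{CKSTT}. As in \cite{CRSW,VZ}, the point is that the modified energy grows more slowly than the modified kinetic energy. As in \cite{VZ}, the commutator between $I$ and the non-algebraic nonlinearity is handled with Strichartz estimates and the H\"older continuity of the derivative of the nonlinearity. We work with an operator of order $-1$, which gives a scale-invariant almost conservation law for all $L^2$ solutions. The commutator bound behind it is an $s=0$ counterpart of those in \cite{MMSZ}, and like them it rests on cancelling the linear Taylor term.

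If the solution reaches a high frequency while its Strichartz size is still moderate, this law places it near a zero-energy function. The inequalities of Merle and Rapha\"el then apply to each link of the chain, with small errors at the junctions. Since the solution has concentrated quickly, its concentration parameter $b$ must at some time be much larger than these errors. As in \cite{R}, it is trapped from then on.

Section~\ref{sec:prelim} fixes notation and collects basic estimates. Section~\ref{sec:H1} reviews the $H^1$ theory at zero energy. In Section~\ref{sec:energy} we control the modified energy, and in Section~\ref{sec:crit} we prove a criterion for log-log blowup. The three theorems are deduced in Sections~\ref{sec:p1}--\ref{sec:p3}.

\section{Preliminaries}\label{sec:prelim}

We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. All solutions have mass at most $2M(Q)$, and constants depend only on $d$ unless we say otherwise. The Fourier transform is unitary, and $P_{\le N}$, $P_{>N}$ are the sharp projections onto $|\xi|\le N$ and $|\xi|>N$. We write $\|\cdot\|_r$ for norms on $\R^d$, $\|\cdot\|_{L^r(J)}$ for norms on $J\times\R^d$, and $\langle f,g\rangle:=\int f\bar g$.

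Let $p:=4/d$ and $F(z):=|z|^pz$, so that $q=2+p\le6$ and $q'=q/(1+p)$. The real derivative $F'$ obeys $|F'(z)|\lesssim|z|^p$ and
\begin{equation}\label{holder}
|F'(z)-F'(w)|\lesssim|z-w|^\mu(|z|+|w|)^{p-\mu}.
\end{equation}
We use the Gagliardo--Nirenberg inequality $\|f\|_q^q\lesssim\|f\|_2^p\|\nabla f\|_2^2$ and the Strichartz estimate
$$
\|v\|_{\mathcal S(J)}:=\|v\|_{L^\infty_tL^2_x(J\times\R^d)}+\|v\|_{L^q(J)}\lesssim\|v(t_0)\|_2+\|iv_t+\Delta v\|_{L^{q'}(J)}.
$$
The next lemma is standard; see \cite{CW} and \cite[\S3]{KV}. It follows from the Strichartz estimate after subdividing $J$.

\begin{lemma}\label{lem:stab}
Let $v$ solve \eqref{nls} on an interval $J\ni t_0$, with $\|v\|_{L^q(J)}\le C_*$; the case $v=0$ is allowed. Let $\|\phi\|_2\lesssim1$, and suppose that $\vartheta:=\|e^{i(t-t_0)\Delta}\phi\|_{L^q(J)}$ is sufficiently small in terms of $C_*$. Then the solution with $u(t_0)=v(t_0)+\phi$ exists on $J$, and
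$$
\|u-v-e^{i(t-t_0)\Delta}\phi\|_{\mathcal S(J)}\lesssim_{C_*}\vartheta.
$$
\end{lemma}

Our smoothing operator and modified kinetic norm are
$$
I_N:=(1-N^{-2}\Delta)^{-1/2},\qquad K_N(f):=\|\nabla I_Nf\|_2=N[f]_N.
$$
As $N$ increases, $[f]_N$ decreases from $\|f\|_2$ to $0$, while $K_N(f)$ increases. Hence $[f]_N\sim[f]_{N'}$ when $N\sim N'$. Plancherel's theorem gives $\|P_{>N}f\|_2\le\sqrt2\,[f]_N$ and, for $0<s<1$,
\begin{equation}\label{sob}
[f]_N\le N^{-s}\|f\|_{\dot H^s},\qquad\|f\|_{\dot H^s}^2=c_s\int_0^\infty N^{2s-3}K_N(f)^2\,dN.
\end{equation}
By the Mikhlin multiplier theorem, for $1<r<\infty$,
\begin{equation}\label{mikh}
\|\nabla I_Nf\|_r\lesssim N\|f\|_r,\qquad\|f-I_Nf\|_r\lesssim N^{-1}\|\nabla I_Nf\|_r.
\end{equation}
The operator $I_N$ is convolution with $N^dk(N\cdot)$, where the Bessel kernel $k$ is a probability density, \cite[Ch.~V]{St}. The kernel of $\nabla I_1$ is the principal value of $\nabla k$. Since $k(y)+|\nabla k(y)|\lesssim|y|^{-d}e^{-|y|/2}$, we have
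\begin{equation}\label{kernel}
\int|y|^\mu\bigl(k(y)+|\nabla k(y)|\bigr)\,dy<\infty.
\end{equation}

The norm $[\,\cdot\,]_1$ ignores very low frequencies, but these are harmless on bounded regions of spacetime.

\begin{lemma}\label{lem:low}
If $\|\phi\|_2\lesssim1$ and $[\phi]_1\le\vartheta\le1$, then for $R\ge1$
$$
\|e^{it\Delta}\phi\|_{L^q([0,2])}\lesssim\vartheta^{1/q},\qquad\|\phi\|_{L^2(|y|\le R)}\lesssim R^{d/2}\vartheta^{1/4}.
$$
\end{lemma}

\begin{proof}
Let $r:=\vartheta^{1/2}$. Then $\|P_{>r}\phi\|_2\lesssim\vartheta^{1/2}$. By Bernstein's inequality, $\|e^{it\Delta}P_{\le r}\phi\|_q\lesssim r^{2/q}$ and $\|P_{\le r}\phi\|_\infty\lesssim r^{d/2}$. Both claims follow.
\end{proof}

Fix a small constant $c_0=c_0(d)>0$. For $\|f\|_2>c_0$, define the \emph{frequency} $\ell(f)$ to be the unique $N$ with $[f]_N=c_0$. It depends continuously on $f\in L^2$. Solutions with $\|u_0\|_2\le c_0$ are global, and we disregard them. For other solutions we write $\ell(t):=\ell(u(t))$.

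\begin{lemma}\label{lem:freq}
If $N\ge\ell(f)$, then
\begin{equation}\label{coerc}
c_0\ell(f)\le K_N(f),\qquad K_N(f)^2\le4E(I_Nf)+C\ell(f)^2.
\end{equation}
There is $c=c(d)>0$ such that every solution satisfies
\begin{equation}\label{lwp}
t+c^2\ell(t)^{-2}<T,\qquad S\bigl(t,t+c^2\ell(t)^{-2}\bigr)\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=\ell(f)$. The first bound is the monotonicity of $K_N$. Splitting $I_Nf$ at frequency $\ell$ and applying Gagliardo--Nirenberg to each part gives $\|I_Nf\|_q^q\lesssim\ell^2+c_0^pK_N(f)^2$. This proves the second bound if $c_0$ is small. The same splitting, with Bernstein and Strichartz, gives $\|e^{it\Delta}f\|_{L^q([0,c^2\ell^{-2}])}\lesssim c^{2/q}+c_0$. Now \eqref{lwp} follows from Lemma~\ref{lem:stab} with $v=0$.
\end{proof}

\section{The $H^1$ theory at zero energy}\label{sec:H1}

Let $\Lambda:=\frac d2+y\cdot\nabla$ and $V:=\frac2dQ^{p-1}y\cdot\nabla Q$. The \emph{spectral property} is the assertion that
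$$
\int|\nabla\eps|^2+(1+p)V\eps_1^2+V\eps_2^2\ \gtrsim\ D(\eps):=\int|\nabla\eps|^2+|\eps|^2e^{-|y|}
$$
for all $\eps=\eps_1+i\eps_2\in H^1$ such that $\eps_1$ is orthogonal to $Q,\Lambda Q,yQ$ and $\eps_2$ is orthogonal to $\Lambda Q,\Lambda^2Q,\nabla Q$. We assume it from now on. It enters only through Proposition~\ref{prop:MR}.

We recall the objects of \cite{MRjams}. They depend on two small parameters $0<\eta\ll a\ll1$. The localized self-similar profiles $Q_b$, defined for small $b\in\R$, form a $C^1$ family with $Q_0=Q$, and they are supported in $|y|\le2/|b|$. As $b\to0$, we have $Q_b\to Q$ and $\partial_bQ_b\to-\frac i4|y|^2Q$ in an exponentially weighted $C^2$ norm. A function $g$ that is close in $H^1$ to $Q$, up to symmetries, has a locally unique decomposition
\begin{equation}\label{decomp}
g=\frac{e^{i\gamma}}{\lambda^{d/2}}(Q_b+\eps)\Bigl(\frac{\cdot-x}\lambda\Bigr),\qquad
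\operatorname{Re}\langle\eps,\Psi\rangle=0\ \text{ for }\Psi=|y|^2Q_b,\ yQ_b,\ i\Lambda Q_b,\ i\Lambda^2Q_b.
\end{equation}
It comes from the implicit function theorem: the Jacobian of these pairings with respect to $(b,\lambda,x,\gamma)$ is invertible at $Q$.

For $b>0$ let $A:=e^{a\pi/b}$. The Lyapunov functional of \cite{MRjams} is a fixed positive multiple of
\begin{equation}\label{J}
h(b)+2\operatorname{Re}\langle\eps,Q_b\rangle+\int\chi(y/A)|\eps|^2\,dy-c_1b\operatorname{Im}\langle\eps,\Lambda\tilde\zeta_b\rangle.
\end{equation}
Here $c_1$ is a constant and $\chi$ is a smooth cutoff supported in $|y|\le3$. The function $h$ has bounded derivative, and $h(b)/b^2$ has a positive limit as $b\to0$. The truncated radiation $\tilde\zeta_b$ is supported in $|y|\le2A$ and obeys $\|\tilde\zeta_b\|_{H^1}+\|\partial_b\tilde\zeta_b\|_{H^1}\lesssim A^{C(d)}$. We denote by $\cJ$ the multiple of \eqref{J} for which the first term is asymptotic to $b^2$. Finally, set
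$$
Z(\alpha'):=\{g\in H^1\setminus\{0\}:\ E(g)=0,\ P(g)=0,\ M(g)\le M(Q)+\alpha'\}.
$$

\begin{proposition}[Merle and Rapha\"el]\label{prop:MR}
Let $0<\nu\le\frac1{100}$ and $G(b):=e^{-(\pi-\nu)/|b|}$. For sufficiently small $\eta\ll a$, there are constants $c_2,C_2>0$ such that the following holds whenever $\alpha_\nu>0$ is small enough. Every $g\in Z(\alpha_\nu)$ has a decomposition \eqref{decomp}, and $|b|+\|\eps\|_{H^1}$ tends to $0$ uniformly as $\alpha_\nu\to0$. Along any solution of \eqref{nls} with data in $Z(\alpha_\nu)$, in the rescaled time $d\tau=\lambda^{-2}dt$ and with $D=D(\eps)$,
\begin{gather}
b_\tau\ge c_2D-G(b),\label{vir}\\
\Bigl|\frac{\lambda_\tau}\lambda+b\Bigr|\le C_2D+G(b),\qquad|x_\tau|\le C_2\lambda.\label{mod}
\end{gather}
Moreover, while $b>0$,
\begin{gather}
\cJ_\tau\le-e^{-(\pi+\nu)/b},\label{lyap}\\
c_2D+(1-\nu)b^2\le\cJ\le(1+\nu)b^2+e^{\nu/b}D.\label{Jsize}
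\end{gather}
\end{proposition}

In \cite{MRjams}, \eqref{mod} is part of Lemma~5, \eqref{vir} is Proposition~2, and \eqref{lyap} is Proposition~4. The bounds \eqref{Jsize} are the two-sided estimate for $\cJ$ proved after Proposition~4. See also \cite{MRgafa,MRinv,R} and the summary in \cite[\S1.3]{F}. These estimates are stated there with additional terms proportional to $\lambda^2E$, which vanish in our case. They are expressed through a quantity $\Gamma_b$ with $e^{-(1+C\eta)\pi/|b|}\le\Gamma_b\le e^{-(1-C\eta)\pi/|b|}$. We have absorbed the factors $\Gamma_b^{\pm Ca}$ and the powers of $A$ by taking $a\ll\nu$.

We need two complements. In the first, constants may depend on $\nu$.

\begin{lemma}\label{lem:cont}
Let $g,g'\in Z(\alpha_\nu)$ have parameters $(b,\lambda,x,\gamma)$ and $(b',\lambda',x',\gamma')$, and suppose $[g-g']_{1/\lambda}\le\vartheta\ll1$. Then, with $\gamma$ taken modulo $2\pi$,
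$$
|b-b'|+|\log(\lambda'/\lambda)|+|x-x'|/\lambda+|\gamma-\gamma'|\lesssim\vartheta^{1/4}.
$$
If moreover $b>0$ and $\vartheta^{1/4}\le b^4$, then $|\cJ(g)-\cJ(g')|\lesssim e^{1/b}\vartheta^{1/4}$.
\end{lemma}

\begin{proof}
We may assume $(\lambda,x,\gamma)=(1,0,0)$. By Lemma~\ref{lem:low}, the pairing of $g-g'$ with a fixed exponentially decaying function is $O(\vartheta^{1/4})$. In particular $\langle g',Q\rangle$ is close to $M(Q)$. Since $g'$ is close in $L^2$ to the soliton with parameters $(\lambda',x',\gamma')$, these parameters are close to $(1,0,0)$.

Regard the pairings in \eqref{decomp} for $g'$ as a function of the parameters. This function vanishes at $(b',\lambda',x',\gamma')$ and is $O(\vartheta^{1/4})$ at $(b,1,0,0)$. Its Jacobian near these points is close to a fixed invertible matrix. This proves the first claim.

Under the additional hypothesis, $A(b')\sim A(b)$. By the first claim, Lemma~\ref{lem:low}, and $\|g'\|_{H^1}\lesssim1$,
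$$
\|\eps-\eps'\|_{L^2(|y|\le10A)}\lesssim A^{1+d/2}\vartheta^{1/4}.
$$
The expression \eqref{J} involves $\eps$ only on this ball, and its dependence on $b$ is Lipschitz with constant $O(A^{C(d)})$. As $a$ is small in terms of $d$, the second claim follows.
\end{proof}

\begin{lemma}\label{lem:corr}
There is $\alpha_0>0$ with the following property. Suppose $w\in H^1\setminus\{0\}$, $M(w)\le M(Q)+\alpha_0$, and
$$
\frac{|E(w)|}{\|\nabla w\|_2^2}+\frac{|P(w)|}{\|\nabla w\|_2}\le\vartheta\le\alpha_0.
$$
Then there is $g\in H^1$ with $E(g)=0$, $P(g)=0$, and
$$
\|g-w\|_2+\|\nabla(g-w)\|_2/\|\nabla w\|_2\lesssim\vartheta.
$$
\end{lemma}

\begin{proof}
Rescale so that $\|\nabla w\|_2=\|\nabla Q\|_2$. By the variational characterization of $Q$ (see \cite{W,MRann,R}), after a translation and a phase rotation $\|w-Q\|_{H^1}$ is as small as we wish, provided $\alpha_0$ is small. Consider the $C^1$ map
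$$
\R\times\R^d\ni(r,\xi)\mapsto(E,P)\bigl(w+rQ+i(\xi\cdot y)Q\bigr).
$$
When $w=Q$, its Jacobian at the origin is $M(Q)\operatorname{diag}(-1,1,\dots,1)$. The inverse function theorem therefore applies uniformly for $w$ near $Q$, and gives a zero with $|r|+|\xi|\lesssim\vartheta$.
\end{proof}

We always take $\alpha_\nu\le\alpha_0$.

\section{Growth of the modified energy}\label{sec:energy}

The goal of this section is Proposition~\ref{prop:shadow}, which approximates a rough solution by a function of zero energy and momentum. We begin with the commutator.

\begin{lemma}\label{lem:comm}
Let $w:=I_Nu$, $U:=\|u\|_{L^q(J)}$, $W:=\|\nabla w\|_{L^q(J)}$, and $\cC:=I_NF(u)-F(w)$. Then
$$
\|\cC\|_{L^{q'}(J)}\lesssim U^p\,W/N,\qquad\|\nabla\cC\|_{L^{q'}(J)}\lesssim U^{p-\mu}\,W\,(W/N)^\mu.
$$
In particular, $\|\nabla I_NF(u)\|_{L^{q'}(J)}\lesssim U^pW$.
\end{lemma}

\begin{proof}
Put $z:=u-w$, so that $\|z\|_{L^q(J)}\lesssim W/N\lesssim U$ by \eqref{mikh}. The first bound follows from \eqref{mikh}, H\"older's inequality, and
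$$
\cC=I_N\bigl(F(u)-F(w)\bigr)+(I_N-1)F(w).
$$

For the second, let $m:=F'(w)$, acting as a real-linear multiplication operator. Write $F(u)=F(w)+mz+R$. By \eqref{holder}, $|R|\lesssim|z|^{1+\mu}(|u|+|w|)^{p-\mu}$. We have
$$
\partial_jF(w)=m\,\partial_jI_Nu=m\,I_N\partial_jw+m\,\partial_jI_Nz,
$$
and therefore
\begin{equation}\label{commid}
\partial_j\cC=[I_N,m]\,\partial_jw+[\partial_jI_N,m]\,z+\partial_jI_NR.
\end{equation}
By \eqref{holder} and H\"older's inequality,
$$
\|m(\cdot-y)-m\|_{L^{q/p}(J)}\lesssim U^{p-\mu}(|y|W)^\mu.
$$
Write the two commutators in \eqref{commid} using their real kernels, and apply Minkowski's inequality and \eqref{kernel}. Their $L^{q'}(J)$ norms are bounded by constant multiples of
$$
N^{-\mu}U^{p-\mu}W^\mu\cdot W\qquad\text{and}\qquad N^{1-\mu}U^{p-\mu}W^\mu\cdot W/N.
$$
By \eqref{mikh}, the last term in \eqref{commid} is $O(NU^{p-\mu}(W/N)^{1+\mu})$. This proves the second bound. The final assertion follows from it and $\|\nabla F(w)\|_{L^{q'}(J)}\lesssim U^pW$.
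\end{proof}

\begin{lemma}[Almost conservation]\label{lem:almost}
Let $u$ solve \eqref{nls} on $J$, with $\|u\|_{L^q(J)}$ below a small constant. For $t_0,t\in J$, $N>0$, and $K:=K_N(u(t_0))$,
\begin{align*}
|E(I_Nu(t))-E(I_Nu(t_0))|&\lesssim K^2(K/N)^\mu,\\
|P(I_Nu(t))-P(I_Nu(t_0))|&\lesssim K(K/N)^\mu.
\end{align*}
\end{lemma}

\begin{proof}
Keep the notation of Lemma~\ref{lem:comm}, and note that $K/N\lesssim1$. The Strichartz estimate gives $\|\nabla w\|_{\mathcal S(J)}\lesssim K+U^pW$, and $W$ is finite by \eqref{mikh}. Hence $\|\nabla w\|_{\mathcal S(J)}\lesssim K$.

Let $v$ be the $H^1$ solution of \eqref{nls} with $v(t_0)=w(t_0)$. Since $I_N$ is a contraction on $L^q$, the free evolution of $w(t_0)$ has $L^q(J)$ norm $O(U)$. Thus $v$ exists on $J$, with $\|v\|_{L^q(J)}\lesssim U$ and $\|\nabla v\|_{\mathcal S(J)}\lesssim K$. As $iw_t+\Delta w+F(w)=-\cC$, Strichartz and Lemma~\ref{lem:comm} yield
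$$
\|w-v\|_{\mathcal S(J)}\lesssim K/N.
$$
Next,
$$
\nabla\bigl(F(w)-F(v)\bigr)=F'(v)\nabla(w-v)+\bigl(F'(w)-F'(v)\bigr)\nabla w.
$$
In the Strichartz estimate for $\nabla(w-v)$, the first term is absorbed because $U$ is small. By \eqref{holder}, the second is $O((K/N)^\mu K)$ in $L^{q'}(J)$, as is $\nabla\cC$. Hence
$$
\|\nabla(w-v)\|_{\mathcal S(J)}\lesssim K(K/N)^\mu.
$$
By Gagliardo--Nirenberg, at each time $\|w\|_q+\|v\|_q\lesssim K^{2/q}$ and $\|w-v\|_q\lesssim K^{2/q}(K/N)^\mu$. It follows that $|E(w)-E(v)|\lesssim K^2(K/N)^\mu$ and $|P(w)-P(v)|\lesssim K(K/N)^\mu$. Since $E(v)$ and $P(v)$ are constant, the lemma follows.
\end{proof}

Now let $\omega$ be a modulus and $u_0\in X(\omega)$. Define
$$
\ell^*(t):=\max_{0\le t'\le t}\ell(t'),\qquad\varrho(t):=\omega(\ell^*(t)),\qquad L(t):=\varrho(t)^{1/2}\ell^*(t).
$$
The nonincreasing function $\varrho$ is the small parameter in all that follows.

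\begin{proposition}\label{prop:long}
Suppose that $\varrho=\varrho(t)$ is sufficiently small and $S(0,t)\le\varrho^{-\mu/4}$. Let $\ell^*=\ell^*(t)$ and $N:=\varrho^{-1/2}\ell^*$. Then
\begin{equation}\label{EP}
|E(I_Nu(t))|\lesssim\varrho^{\mu/4}(\ell^*)^2,\qquad|P(I_Nu(t))|\lesssim\varrho^{\mu/4}\ell^*,
\end{equation}
and
\begin{equation}\label{Kall}
K_{N'}(u(t))\lesssim K_{N'}(u_0)+\min\{N',\ell^*\}\qquad\text{for all }N'>0.
\end{equation}
\end{proposition}

\begin{proof}
Fix $N'\ge N$ and put $H:=\ell^*+K_{N'}(u_0)$. Then $H/N'\le\varrho^{1/2}+\omega(N')\le2\varrho^{1/2}$. Suppose that $K_{N'}(u)\le C_*H$ on $[0,t']$, where $t'\le t$. Divide $[0,t']$ into $O(\varrho^{-\mu/4})$ intervals on which Lemma~\ref{lem:almost} applies. Summing the increments, we obtain
\begin{align*}
|E(I_{N'}u(t'))|&\lesssim K_{N'}(u_0)^2+C_*^{2+\mu}\varrho^{\mu/4}H^2,\\
|P(I_{N'}u(t'))|&\lesssim K_{N'}(u_0)+C_*^{1+\mu}\varrho^{\mu/4}H.
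\end{align*}
Since $N'\ge\ell(t')$, \eqref{coerc} then gives
$$
K_{N'}(u(t'))^2\lesssim H^2\bigl(1+C_*^{2+\mu}\varrho^{\mu/4}\bigr).
$$
For $C_*=C_*(d)$ large and $\varrho$ small, this improves the hypothesis. By continuity, these bounds hold at $t'=t$. This proves \eqref{Kall} for $N'\ge N$.

For $N'=N$ we have $K_N(u_0)\le N\omega(N)\le\varrho^{1/2}\ell^*$. This gives \eqref{EP}, and also $K_N(u(t))\lesssim\ell^*$. For $N'\le N$, \eqref{Kall} now follows from $K_{N'}\le K_N$ and $K_{N'}(u(t))\le N'\|u_0\|_2$.
\end{proof}

We call a time $t<T$ \emph{good} if
\begin{equation}\label{good}
S(0,t)\le\varrho(t)^{-4\kappa}\qquad\text{and}\qquad\ell(t)\ge\varrho(t)^\kappa\ell^*(t).
\end{equation}

\begin{proposition}\label{prop:shadow}
Let $t$ be good, with $\varrho=\varrho(t)$ sufficiently small in terms of $\nu$. Suppose that
\begin{equation}\label{masshyp}
\|P_{>L(t)}u(t)\|_2^2\le M(Q)+\tfrac12\alpha_\nu.
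\end{equation}
Then there is $g\in Z(\alpha_\nu)$ with $\|\nabla g\|_2\sim\ell(t)$ and $[u(t)-g]_{\ell(t)}\lesssim\varrho^{\mu/8}$.
\end{proposition}

\begin{proof}
We suppress $t$ and take $N$ as in Proposition~\ref{prop:long}. By \eqref{EP} and \eqref{good},
$$
|E(I_Nu)|\lesssim\varrho^{\mu/8}\ell^2,\qquad|P(I_Nu)|\lesssim\varrho^{\mu/8}\ell.
$$
Hence $K_N(u)\sim\ell$ by \eqref{coerc}. Let $w:=P_{>L}I_Nu$, and note that $L/\ell\le\varrho^{1/2-\kappa}$. Removing the frequencies below $L$ changes the $\dot H^1$ norm and the momentum by $O(L)$, and the $L^q$ norm by $O(L^{2/q})$. Since $(\frac12-\kappa)\frac2q\ge\frac18$, we get
$$
\|\nabla w\|_2\sim\ell,\qquad|E(w)|\lesssim\varrho^{\mu/8}\ell^2,\qquad|P(w)|\lesssim\varrho^{\mu/8}\ell.
$$
By \eqref{mikh}, we also have
$$
[u-w]_\ell\le\|u-I_Nu\|_2+[P_{\le L}I_Nu]_\ell\lesssim\ell/N+L/\ell\lesssim\varrho^{\mu/8}.
$$
Finally $M(w)\le M(Q)+\frac12\alpha_\nu$ by \eqref{masshyp}. Lemma~\ref{lem:corr} now provides $g$.
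\end{proof}

\section{A criterion for log-log blowup}\label{sec:crit}

This section contains the main step. Note that blowup is not among the hypotheses.

\begin{proposition}\label{prop:crit}
Let $\omega$ be a modulus and $0<\nu\le\frac1{100}$. There is $\ell_0=\ell_0(d,\omega,\nu)$ with the following property. Let $u_0\in X(\omega)$ and $0\le t_*<T$, and put $\ell_*:=\ell^*(t_*)$. Assume that
\begin{equation}\label{crit}
\ell_*\ge\ell_0,\qquad S(0,t_*)\le\omega(\ell_*)^{-\kappa},
\end{equation}
and that \eqref{masshyp} holds whenever $\ell^*(t)\ge\ell_*^{1/2}$. Then $T\le t_*+1/\ell_*$, and $u$ satisfies Definition~\ref{def:ll} with \eqref{law} replaced by
\begin{equation}\label{lawnu}
\limsup_{t\to T}\Bigl|\lambda(t)^2\,\frac{\log|\log(T-t)|}{T-t}-2\pi\Bigr|\le C\nu,
\end{equation}
where $C$ is an absolute constant. Moreover, $\ell^*(t)\sim\ell(t)\sim1/\lambda(t)$ for $t$ close to $T$.
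\end{proposition}

In the proof, constants may depend on $d$ and $\nu$. We first fix $\alpha_\nu$ small, so that $b$ and $\eps$ are as small as needed, and then take $\ell_0$ large. Put $\varrho_*:=\omega(\ell_*)$. Replacing $t_*$ by an earlier time, we may assume $\ell(t_*)=\ell_*$. We shall repeatedly use that $\omega(N)\sim\omega(N')$ when $N\sim N'$.

\subsection*{Step 1: One link of the chain}
Let $t_k$ be a good time with $\ell^*(t_k)\ge\ell_*^{1/2}$. Let $g_k$ be given by Proposition~\ref{prop:shadow}, let $\lambda_k$ be its scale, and let $v_k$ be the solution of \eqref{nls} with $v_k(t_k)=g_k$. Then $\lambda_k\sim1/\ell(t_k)$. By \eqref{mod}, $v_k$ exists for one unit of its rescaled time, and its scale changes by at most ten percent in that time. Call the end of this period $t_{k+1}$.

On $J_k:=[t_k,t_{k+1}]$ we have $\|v_k\|_{L^q(J_k)}\sim1$. After rescaling, Lemmas~\ref{lem:low} and~\ref{lem:stab} show that $u$ exists on $J_k$, with
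\begin{equation}\label{link}
S(t_k,t_{k+1})\sim1,\qquad\sup_{t\in J_k}[u(t)-v_k(t)]_{1/\lambda_k}\lesssim\varrho(t_k)^{\mu/48}.
\end{equation}
Here we used that $e^{it\Delta}$ preserves $[\,\cdot\,]_N$ and that $q\le6$.

After rescaling by $\lambda_k$, $v_k(t)$ is close in $H^1$ to a soliton of scale about $1$. Thus $[v_k(t)]_N$ exceeds $2c_0$ when $N\lambda_k$ is a small constant, and is less than $c_0/2$ when $N\lambda_k$ is a large constant. By \eqref{link}, there is $C_0=C_0(d)$ such that
\begin{equation}\label{scales}
C_0^{-1}\le\lambda_k\,\ell(t)\le C_0\qquad\text{for }t\in J_k.
\end{equation}
In particular, $\varrho(t)\sim\varrho(t_k)$ on $J_k$. It follows from \eqref{link} and \eqref{scales} that $t_{k+1}$ is good, provided that
\begin{equation}\label{better}
S(0,t_k)\lesssim\varrho(t_k)^{-3\kappa}\qquad\text{and}\qquad\ell(t_k)\gtrsim\ell^*(t_k),
\end{equation}
with constants independent of $k$ and $\ell_*$.

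Let $B:=100C_0^2$. Since $\omega(\ell(0))\ge c_0$, the frequency $\ell(0)$ is bounded in terms of $\omega$. Hence there is a last time $t_0<t_*$ with $\ell(t_0)=\ell_*/B$. On $[t_0,t_*]$ we have $\ell\sim\ell^*\sim\ell_*$ and $\varrho\sim\varrho_*$. By \eqref{crit}, all these times are good. Starting from $t_0$, we construct $t_1<t_2<\cdots$ for as long as these times are good.

\subsection*{Step 2: Differential inequalities}
Suppose that $t_k$ and $t_{k+1}$ are good. Both $v_k(t_{k+1})$ and $g_{k+1}$ lie in $Z(\alpha_\nu)$, and both are close to $u(t_{k+1})$. By \eqref{link} and Lemma~\ref{lem:cont}, their parameters differ by $O(\varrho^{\mu/192})$. This is much smaller than
$$
\mathcal E:=\varrho(t)^{40\kappa}=\varrho(t)^{\mu/200}.
$$

Let $\tau$ be the continuous time variable that agrees on each $J_k$, up to an additive constant, with the rescaled time of $v_k$. Each $J_k$ has length $1$ in $\tau$; the origin of $\tau$ will be fixed in Step~3. For $\Phi=b$ or $\log\lambda$, and later for $\Phi=\cJ$, define on $J_k$
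$$
\Phi(\tau):=\Phi(v_k(t))+\bigl(\tau-\tau(t_k)\bigr)\bigl(\Phi(g_{k+1})-\Phi(v_k(t_{k+1}))\bigr).
$$
These functions are continuous and piecewise $C^1$, and $dt=(1+O(\mathcal E))\lambda^2d\tau$. On $J_k$, let $x$, $\gamma$, $\eps$, and $D$ be those of $v_k$. A prime denotes $d/d\tau$. From \eqref{vir} and \eqref{mod},
\begin{equation}\label{ode}
b'\ge c_2D-G(b)-\mathcal E,\qquad\Bigl|\frac{\lambda'}\lambda+b\Bigr|\le C_2D+G(b)+\mathcal E.
\end{equation}
Eliminating $D$ and integrating, we obtain for $\tau_1\le\tau_2$
\begin{equation}\label{int}
\Bigl|\log\frac{\lambda(\tau_1)}{\lambda(\tau_2)}-\int_{\tau_1}^{\tau_2}b\Bigr|\le C_1|b(\tau_2)-b(\tau_1)|+2C_1\int_{\tau_1}^{\tau_2}\bigl(G(b)+\mathcal E\bigr),
\end{equation}
where $C_1:=\max\{1,C_2/c_2\}$. As $b$ is small, the first term on the right is at most $1$, and $2C_1G(b)\le|b|/4$.

\subsection*{Step 3: The parameter $b$ becomes positive}
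Let $n$ be the last index with $t_n\le t_*$. By \eqref{link} and \eqref{crit}, $n\lesssim\varrho_*^{-\kappa}$. By \eqref{scales}, $\lambda_0/\lambda_n\ge B/C_0^2=100$. Apply \eqref{int} between $t_0$ and $t_n$. The contribution of $\mathcal E$ is $O(\varrho_*^{39\kappa})$, so
$$
4\le\log\frac{\lambda_0}{\lambda_n}\le2+\int\Bigl(b+\frac{|b|}4\Bigr)\le2+\frac54\,n\max\{0,\max b\}.
$$
Hence at some time in $[t_0,t_n]$ the parameter $b$ takes a value $b_*\ge1/n\gtrsim\varrho_*^\kappa$. We fix the origin of $\tau$ so that this time is
$$
\tau_*:=(2/b_*)^3\lesssim\varrho_*^{-3\kappa}.
$$
Note that $\tau_*$ is large, because $b_*$ is small, and that $\lambda(\tau_*)\sim1/\ell_*$.

\subsection*{Step 4: Trapping}
We claim that for $\tau\ge\tau_*$, as long as the chain is defined,
\begin{equation}\label{boot}
b\ge\tau^{-1/3}\qquad\text{and}\qquad\mathcal E\le\tau^{-10}.
\end{equation}
Both inequalities are strict at $\tau_*$. Suppose that they hold on $[\tau_*,\tau]$. Then $2C_1(G(b)+\mathcal E)\le b/2$ there, and \eqref{int} gives
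\begin{equation}\label{decay}
\log\frac{\lambda(\tau_1)}{\lambda(\tau)}\ge\frac34\bigl(\tau^{2/3}-\tau_1^{2/3}\bigr)-1\qquad\text{for }\tau_*\le\tau_1\le\tau.
\end{equation}
So $\lambda$ is decreasing up to a constant factor. Together with \eqref{scales} and $\lambda(\tau_*)\sim1/\ell_*$, this shows that
\begin{equation}\label{comp}
\ell^*(t)\sim\ell(t)\sim1/\lambda(\tau).
\end{equation}
Now take $\tau_1=\tau_*$ in \eqref{decay}. We have $\varrho(t)\lesssim\varrho_*$, and $\log N\le\omega(N)^{-\kappa}$ for large $N$. Therefore
$$
\tau^{2/3}\lesssim\tau_*^{2/3}+\log\ell^*(t)\lesssim\varrho(t)^{-2\kappa},\qquad\text{that is,}\qquad\tau\lesssim\varrho(t)^{-3\kappa}.
$$
Thus $\mathcal E\tau^{10}\lesssim\varrho(t)^{10\kappa}\ll1$, and the second inequality in \eqref{boot} is strict. If equality held in the first, then \eqref{ode} would give
$$
b'\ge-2\tau^{-10}>-\tfrac13\tau^{-4/3}=(\tau^{-1/3})'
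$$
for the derivative from the left, which is impossible. This proves \eqref{boot}.

By \eqref{link}, we also get $S(0,t)\lesssim\varrho_*^{-\kappa}+\tau\lesssim\varrho(t)^{-3\kappa}$. With \eqref{comp}, this verifies \eqref{better} at every good $t_k$ with $k\ge n$. By induction, the chain is defined for all $k$. Since each link adds $\sim1$ to the Strichartz size, $t_k\to T$. Finally, \eqref{decay} and $\varrho_*\ge\omega(1)/\ell_*$ yield
$$
T-t_*\lesssim\int_{\tau_*}^\infty\lambda^2\,d\tau\lesssim\ell_*^{-2}\tau_*^{1/3}\lesssim\ell_*^{-2}\varrho_*^{-\kappa}\ll\ell_*^{-1}.
$$

From now on $\tau\to\infty$, and constants may depend on $u$, except in terms written $O(\nu)$.

\subsection*{Step 5: The law for $b$}
This step follows the reasoning of \cite{MRgafa,MRjams}. Let $\hat b:=b-\tau^{-9}$. By \eqref{ode} and \eqref{boot}, $\hat b'\ge-G(b)\ge-2G(\hat b)$. Hence
$$
\bigl(e^{(\pi-2\nu)/\hat b}\bigr)'\le2\pi\,\hat b^{-2}e^{-\nu/\hat b}\le1.
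$$
Integrating, we find that for large $\tau$
\begin{equation}\label{blow}
b\ge\frac{\pi-3\nu}{\log\tau}\ge\frac3{\log\tau}.
\end{equation}

In particular $e^{1/b}\le\tau^{1/3}$. By Lemma~\ref{lem:cont}, the jumps of $\cJ$ at the junctions are at most $\tau^{-9}$, and $\tau^{-9}\le e^{-27/b}$. So the errors are negligible in \eqref{ode}, \eqref{lyap}, and \eqref{Jsize}. For large $\tau$ we obtain
\begin{gather}
b'\ge c_2D-2G(b),\qquad\cJ'\le-\tfrac12e^{-(\pi+\nu)/b},\label{late1}\\
c_2D+(1-2\nu)b^2\le\cJ\le(1+2\nu)b^2+2e^{\nu/b}D.\label{late2}
\end{gather}

Let $\mathcal H:=\cJ-(1+3\nu)b^2$. Wherever $\mathcal H\ge0$, \eqref{late2} gives $D\ge\frac\nu2b^2e^{-\nu/b}$. Then \eqref{late1} gives
$$
b'\ge\tfrac14c_2\nu\,b^2e^{-\nu/b}>0\qquad\text{and}\qquad\mathcal H'<0.
$$
So once $\mathcal H$ is negative it stays negative. It cannot be nonnegative for all large $\tau$, for then $b'$ would be bounded below by a positive constant, whereas $b$ is bounded. Thus $\cJ\le(1+3\nu)b^2$ for large $\tau$.

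Put $z:=\sqrt\cJ$ and $c_+:=(\pi+\nu)\sqrt{1+3\nu}$. Then $\cJ'\le-\frac12e^{-c_+/z}$, and so
$$
\bigl(e^{c_+/z}\bigr)'\ge\frac{c_+}{4z^3}\ge1.
$$
Hence $z\le c_+/\log(\tau-C)$. Combining this with \eqref{late2} and \eqref{blow}, we conclude that for large $\tau$
\begin{equation}\label{blaw}
b=\frac{\pi+O(\nu)}{\log\tau},\qquad b\le\frac4{\log\tau},\qquad D\lesssim\frac1{(\log\tau)^2}.
\end{equation}

\subsection*{Step 6: The blowup rate}
Since $b\to0$ and $G(b)+\mathcal E=o(b)$, \eqref{int} and \eqref{blaw} give
\begin{equation}\label{lam}
\log\frac{\lambda(\tau)}{\lambda(\tau_2)}=(\pi+O(\nu))\int_\tau^{\tau_2}\frac{d\sigma}{\log\sigma}+o(1)
\end{equation}
as $\tau\to\infty$, uniformly in $\tau_2\ge\tau$. Therefore $\log(1/\lambda)\sim\tau/\log\tau$, and
$$
T-t=(1+o(1))\int_\tau^\infty\lambda(\sigma)^2\,d\sigma=(1+O(\nu))\,\frac{\lambda(\tau)^2\log\tau}{2\pi}.
$$
It follows that $|\log(T-t)|\sim\tau/\log\tau$ and $\log|\log(T-t)|=(1+o(1))\log\tau$. This proves \eqref{lawnu}. It also proves \eqref{size}, because $S(0,t)\sim\tau$ by \eqref{link}.

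By \eqref{mod} and Lemma~\ref{lem:cont}, $x$ varies by $O(\lambda_k)$ over $J_k$ and the following junction. As $\sum\lambda_k<\infty$, $x(t)$ converges.

\subsection*{Step 7: The asymptotic profile}
It remains to prove \eqref{profile}. For $H^1$ solutions this is a result of \cite{MRcmp}; we argue in frequency space. On $J_k$, use the scale of $v_k$ for $\lambda$, which changes it by a factor $1+o(1)$. By \eqref{link} and \eqref{boot},
\begin{equation}\label{resc}
e^{-i\gamma}\lambda^{d/2}u(t,\lambda\cdot+x)=Q_b+\eps+\phi,\qquad\|\phi\|_2\lesssim1,\quad[\phi]_1\le\tau^{-10}.
\end{equation}
By \eqref{blaw} and Lemma~\ref{lem:low}, the right-hand side converges to $Q$ weakly in $L^2$.

Let $N>0$ and let $\psi=P_{\le N}\psi$ have $\|\psi\|_2=1$. By Bernstein's inequality, $\|e^{it\Delta}\psi\|_{L^q(J_k)}\lesssim(\lambda_kN)^{2/q}$. Pair Duhamel's formula with $\psi$, and use \eqref{link} and \eqref{lam} to sum over the links after time $t$. For $t<t'<T$ this gives
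$$
\bigl\|P_{\le N}\bigl(e^{-it'\Delta}u(t')-e^{-it\Delta}u(t)\bigr)\bigr\|_2\lesssim(\lambda(t)N)^{2/q}\log\tau.
$$
The right-hand side tends to $0$ as $t\to T$. Hence $u(t)$ has a weak limit $u^*\in L^2$, and
$$
\bigl|\|P_{\le N}u(t)\|_2-\|P_{\le N}u^*\|_2\bigr|\lesssim(\lambda(t)N)^{2/q}\log\tau.
$$
Take $N=r/\lambda$ with $r:=(\log\tau)^{-q}$. Then $N\to\infty$ and the right-hand side is $1/\log\tau$. By conservation of mass,
\begin{equation}\label{highmass}
\|P_{>r/\lambda}u(t)\|_2^2\to M(u_0)-M(u^*).
\end{equation}

We compute this limit along a sequence. By \eqref{blaw}, $G(b)\le\tau^{-1/2}$. Integrating \eqref{late1} gives $\int_\tau^{2\tau}D\lesssim\tau^{1/2}$, so there are arbitrarily large $\tau$ with $D\lesssim\tau^{-1/2}$. Along these times,
$$
\|P_{>r}(\eps+\phi)\|_2\lesssim r^{-1}\bigl(D^{1/2}+[\phi]_1\bigr)\to0\qquad\text{and}\qquad\|P_{>r}Q_b\|_2\to\|Q\|_2.
$$
By \eqref{resc} and \eqref{highmass}, $M(u^*)=M(u_0)-M(Q)$.

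Let $\mathcal Q(t)$ be the soliton in \eqref{profile}. It tends weakly to $0$, so $u(t)-\mathcal Q(t)$ tends weakly to $u^*$. The weak convergence in \eqref{resc} gives $\langle u(t),\mathcal Q(t)\rangle\to M(Q)$, and hence
$$
\|u(t)-\mathcal Q(t)\|_2^2\to M(u_0)-M(Q)=M(u^*).
$$
So the convergence is strong. This completes the proof of Proposition~\ref{prop:crit}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:p1}

Let $\nu_0:=\frac1{100}$ and $\alpha:=\frac12\alpha_{\nu_0}$. If $M(u_0)<M(Q)+\alpha$, then \eqref{masshyp} holds with $\nu=\nu_0$ at all times. We record that if $T<\infty$, then by \eqref{lwp} and $\beta\kappa=2$,
\begin{equation}\label{rholow}
\varrho(t)^{-\kappa}\ge\omega\bigl(c(T-t)^{-1/2}\bigr)^{-\kappa}\gtrsim|\log(T-t)|^2
\end{equation}
for $t$ close to $T$. In particular, \eqref{size} implies
\begin{equation}\label{strict}
S(0,t)<\varrho(t)^{-\kappa}\qquad\text{for all $t$ close to }T.
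\end{equation}

\begin{lemma}\label{lem:exact}
Let $u_0\in X(\omega)$ with $M(u_0)<M(Q)+\alpha$. If \eqref{crit} holds at some time $t_*<T$ with $\ell_0=\ell_0(d,\omega,\nu_0)$, then $u$ blows up in the log-log regime.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:crit} with $\nu=\nu_0$ gives everything except the exact constant in \eqref{law}. Since $N\omega(N)$ is nondecreasing, $L(t)\to\infty$ as $t\to T$. So \eqref{profile} implies
$$
\limsup_{t\to T}\|P_{>L(t)}u(t)\|_2\le\|Q\|_2.
$$
Hence for any $0<\nu\le\nu_0$, \eqref{masshyp} holds at all times close to $T$. By this and \eqref{strict}, Proposition~\ref{prop:crit} applies with this $\nu$, for $t_*$ close enough to $T$.

We obtain new parameters, whose scale $\lambda^\nu(t)$ satisfies \eqref{lawnu}. The profile $u^*$ is unchanged, being the weak limit of $u(t)$. Thus the difference of the two solitons in \eqref{profile} tends to $0$ in $L^2$, which forces $\lambda^\nu(t)/\lambda(t)\to1$. Therefore $\lambda$ itself satisfies \eqref{lawnu} for every $\nu$. This is \eqref{law}.
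\end{proof}

Now let $u$ be as in Theorem~\ref{thm:main}, and suppose that (i) fails. By \eqref{lwp}, $\ell^*(t)\ge\ell_0$ for $t$ close to $T$. Lemma~\ref{lem:exact} then forces $S(0,t)>\varrho(t)^{-\kappa}$ for all such $t$, and (ii) follows from \eqref{rholow}. By \eqref{size} and \eqref{rholow}, (i) and (ii) cannot both hold.\qed

\section{Proof of Theorem~\ref{thm:Hs}}\label{sec:p2}

Apply Theorem~\ref{thm:main} with $\omega(N)=\|u_0\|_{\dot H^s}N^{-s}$. Here constants may depend on $u$ and $s$. By \eqref{sob} and the definition of $\ell$,
\begin{equation}\label{ellHs}
c_0\,\ell(t)^s\le\|u(t)\|_{\dot H^s}.
\end{equation}

In case (i), \eqref{strict} shows that Propositions~\ref{prop:long} and~\ref{prop:crit} apply at all times close to $T$. In particular $\ell^*\sim\ell\sim1/\lambda$. Inserting \eqref{Kall} into \eqref{sob}, we get
$$
\|u(t)\|_{\dot H^s}^2\lesssim\|u_0\|_{\dot H^s}^2+\int_0^\infty N^{2s-3}\min\{N,\ell^*(t)\}^2\,dN\lesssim\lambda(t)^{-2s}.
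$$
Together with \eqref{ellHs} and \eqref{law}, this gives the stated rate.

In case (ii), $S(0,t)\gtrsim(T-t)^{-\kappa s/2}$. Suppose that $\|u(t)\|_{H^s}\lesssim(T-t)^{-s/2-\theta}$ for some $\theta>0$. By \eqref{ellHs}, $\ell(t)^2\lesssim(T-t)^{-1-2\theta/s}$. By \eqref{lwp}, the interval $[T-2r,T-r]$ is then covered by $O(r^{-2\theta/s})$ intervals of Strichartz size $O(1)$. Summing over dyadic $r$ gives $S(0,t)\lesssim(T-t)^{-2\theta/s}$. Hence $\theta\ge\kappa s^2/4$.\qed

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:p3}

Let $u_0\in X(\omega)$ have mass less than $M(Q)+\alpha$ and blow up in the log-log regime. By \eqref{lwp} and \eqref{strict}, both inequalities in \eqref{crit} are strict for every $t_*$ close to $T$. Fix such a time.

By Lemma~\ref{lem:stab}, data $\tilde u_0$ close to $u_0$ in $L^2$ generate solutions on $[0,t_*]$. The quantities $S(0,t_*)$ and $\ell^*(t_*)$ depend continuously on the data, and $\omega$ is continuous. So \eqref{crit} persists. If also $\tilde u_0\in X(\omega)$ and $M(\tilde u_0)<M(Q)+\alpha$, then Lemma~\ref{lem:exact} shows that $\tilde u$ blows up in the log-log regime. This proves openness.

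For $\tilde u_0$ close enough to $u_0$, Proposition~\ref{prop:crit} also shows that the blowup time of $\tilde u$ lies in $(t_*,t_*+2/\ell^*(t_*)]$, where $\ell^*$ refers to $u$. Letting $t_*\to T$ proves continuity of the blowup time. The last assertion of the theorem follows because each ball of $Y$ or of $H^s$ lies in a single class $X(\omega)$.\qed

\begin{thebibliography}{99}

\bibitem{BW} J.~Bourgain, W.~Wang, \emph{Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{25} (1997), 197--215.

\bibitem{CW} T.~Cazenave, F.~B.~Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14} (1990), 807--836.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, \emph{Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation}, Math. Res. Lett. \textbf{9} (2002), 659--682.

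\bibitem{CR} J.~Colliander, P.~Rapha\"el, \emph{Rough blowup solutions to the $L^2$ critical NLS}, Math. Ann. \textbf{345} (2009), 307--366.

\bibitem{CRSW} J.~Colliander, S.~Raynor, C.~Sulem, J.~D.~Wright, \emph{Ground state mass concentration in the $L^2$-critical nonlinear Schr\"odinger equation below $H^1$}, Math. Res. Lett. \textbf{12} (2005), 357--375.

\bibitem{CRo} J.~Colliander, S.~Roudenko, \emph{A remark on the concentration phenomenon for the $L^2$-critical nonlinear Schr\"odinger equations}, arXiv:math/0610822.

\bibitem{D} B.~Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. \textbf{285} (2015), 1589--1618.

\bibitem{F} C.~Fan, \emph{Log-log blow up solutions blow up at exactly $m$ points}, arXiv:1510.00961.

\bibitem{FM} C.~Fan, D.~Mendelson, \emph{Construction of $L^2$ log-log blowup solutions for the mass critical nonlinear Schr\"odinger equation}, arXiv:2010.07821.

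\bibitem{FMR} G.~Fibich, F.~Merle, P.~Rapha\"el, \emph{Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation}, Phys. D \textbf{220} (2006), 1--13.

\bibitem{HK} T.~Hmidi, S.~Keraani, \emph{Remarks on the blowup for the $L^2$-critical nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{38} (2006), 1035--1047.

\bibitem{KV} R.~Killip, M.~Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity}, Clay Math. Proc. \textbf{17} (2013), 325--437.

\bibitem{KK} B.~Kwak, S.~Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2602.21968.

\bibitem{MMSZ} Z.~Ma, C.~Miao, Y.~Song, J.~Zheng, \emph{Rough log-log blowup solutions to mass-critical NLS in higher dimensions $d\ge3$}, arXiv:2609.29818.

\bibitem{MRann} F.~Merle, P.~Rapha\"el, \emph{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. \textbf{161} (2005), 157--222.

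\bibitem{MRgafa} F.~Merle, P.~Rapha\"el, \emph{Sharp upper bound on the blow-up rate for the critical nonlinear Schr\"odinger equation}, Geom. Funct. Anal. \textbf{13} (2003), 591--642.

\bibitem{MRinv} F.~Merle, P.~Rapha\"el, \emph{On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation}, Invent. Math. \textbf{156} (2004), 565--672.

\bibitem{MRcmp} F.~Merle, P.~Rapha\"el, \emph{Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{253} (2005), 675--704.

\bibitem{MRjams} F.~Merle, P.~Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. \textbf{19} (2006), 37--90.

\bibitem{Pe} G.~Perelman, \emph{On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation}, Ann. Henri Poincar\'e \textbf{2} (2001), 605--673.

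\bibitem{R} P.~Rapha\"el, \emph{Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation}, Math. Ann. \textbf{331} (2005), 577--609.

\bibitem{St} E.~M.~Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{SZ} C.~Sun, J.~Zheng, \emph{Low regularity blowup solutions for the mass-critical NLS in higher dimensions}, J. Math. Pures Appl. \textbf{134} (2020), 255--298.

\bibitem{Tz} N.~Tzirakis, \emph{Mass concentration phenomenon for the quintic nonlinear Schr\"odinger equation in one dimension}, SIAM J. Math. Anal. \textbf{37} (2006), 1923--1946.

\bibitem{VZ} M.~Visan, X.~Zhang, \emph{On the blowup for the $L^2$-critical focusing nonlinear Schr\"odinger equation in higher dimensions below the energy class}, SIAM J. Math. Anal. \textbf{39} (2007), 34--56.

\bibitem{W} M.~I.~Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.

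\bibitem{YRZ} K.~Yang, S.~Roudenko, Y.~Zhao, \emph{Blow-up dynamics and spectral property in the $L^2$-critical nonlinear Schr\"odinger equation in high dimensions}, Nonlinearity \textbf{31} (2018), 4354--4392.

\end{thebibliography}
\end{document}
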